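\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\K}{\mathsf{K}}
\setlist[enumerate]{leftmargin=24pt,itemsep=0pt,topsep=2pt,label=(\roman*)}

\title{\bf\Large Stable semigroups of isometries of hyperbolic space\\ need not be hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a nonempty open set of $N$-tuples of complex M\"obius transformations, each of which generates a purely loxodromic, semidiscrete and inverse-free semigroup, and none of which is uniformly hyperbolic. Throughout this set the forward and backward limit sets meet. Stability therefore does not imply hyperbolicity for semigroups of isometries of hyperbolic three-space, although it does for groups, by a theorem of Sullivan, and for semigroups of isometries of the hyperbolic plane, by a theorem of Avila. The proof rests on a substitution that reproduces the generators at a larger scale and corrects any small error in them.
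\end{abstract}

\section{Introduction}

A guiding principle of conformal dynamics is that a system which cannot be made to bifurcate by a small perturbation ought to be hyperbolic. For rational maps this is Fatou's conjecture. For Kleinian groups it is a theorem of Sullivan \cite{Su}, and for semigroups of real M\"obius transformations it is a theorem of Avila \cite[Proposition~6]{Yo}. Jacques and Short \cite{JS} developed the theory of real semigroups, and they ended by singling out complex semigroups whose two limit sets intersect as the least understood part of the subject. We show that for these semigroups the principle is false.

Let $\mathcal M=\mathrm{PSL}(2,\mathbb C)$, acting on hyperbolic space $\mathbb H^3$ and on the sphere at infinity. Given $\mathcal F=(f_1,\dots,f_N)\in\mathcal M^N$, let $S$ be the semigroup of all products $f_{i_1}\dotsb f_{i_n}$, where $n\geq1$. Following \cite{JS}, we say that $S$ is \emph{semidiscrete and inverse free} if the identity $I$ is not in its closure. The \emph{forward} and \emph{backward limit sets} of $S$ are the sets of accumulation points on the sphere of the orbits of a point of $\mathbb H^3$ under $S$ and $S^{-1}$; see \cite{FMS}. The tuple $\mathcal F$ is \emph{uniformly hyperbolic} if there are $c>0$ and $\lambda>1$ such that every product of length $n$ has norm at least $c\lambda^n$.

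Let $\mathcal H$ be the set of uniformly hyperbolic tuples, and let $\mathcal E$ be the set of tuples for which some product is not loxodromic. We call $\mathcal F$ \emph{stable} if it does not belong to $\overline{\mathcal E}$. The set $\mathcal H$ is open and disjoint from $\mathcal E$, so its members are stable.

\begin{problem}\label{prob}
Is every stable tuple uniformly hyperbolic? That is, is $\overline{\mathcal E}=\mathcal H^c$?
\end{problem}

Avila's theorem says that the answer is yes if $\mathbb C$ is replaced by $\mathbb R$. Sullivan's theorem says that the answer is yes over $\mathbb C$ if positive words are replaced by reduced words in the generators and their inverses. Our main result is that the answer to Problem~\ref{prob} itself is no.

\begin{theorem}\label{main}
For every sufficiently large $N$ there is a nonempty open set $\mathcal U\subset\mathcal M^N$ such that
\begin{enumerate}
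\item for each tuple in $\mathcal U$, every product $g$ of the generators satisfies $|\tr g|>3$
\item there are arbitrarily long words $w_n$ for which the products $w_n(\mathcal F)$ are bounded, uniformly in $n$ and in $\mathcal F\in\mathcal U$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The set $\mathcal U$ meets neither $\overline{\mathcal H}$ nor $\overline{\mathcal E}$. Each tuple in $\mathcal U$ generates a semidiscrete and inverse-free semigroup whose forward and backward limit sets intersect.
\end{corollary}

Let us compare this with what was known. Yoccoz asked whether $\overline{\mathcal H}=\mathcal E^c$ in the real case \cite{Yo,ABY}. Jacques and Short \cite{JS} gave a counterexample, and Christodoulou \cite{Ch} gave one to an amended form of the question. By Avila's theorem, real counterexamples form a nowhere dense set, whereas ours fill an open set. Kassel and Potrie \cite{KP} proved that uniform hyperbolicity follows if the translation lengths of products grow linearly with word length. Theorem~\ref{main} shows that it does not follow from a positive lower bound on translation lengths, even one that persists under all perturbations. For groups, analogues of Sullivan's theorem are known to fail in higher rank over nonarchimedean fields \cite{Ts}.

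Here is the plan. We construct a finite directed graph $\Gamma$ whose edges carry matrices $\tau(e)(y)$ depending on a small parameter $y$. We also construct a substitution that replaces each edge $e$ by a path whose product is, up to a change of coordinates, extremely close to $\tau(e)(y^k)$. This remains so when all the matrices are perturbed independently. The substitution can therefore be iterated, and it yields long words with bounded products. The main difficulty is to ensure that there are no other long cancellations. We achieve this by making each wrong choice of edge leave a definite discrepancy, which brings the cancellation to a halt. Section~\ref{square} shows how to square the errors in any given graph, at the cost of enlarging it. Section~\ref{copy} shows how a small graph can reproduce a much larger one. Section~\ref{renorm} combines the two.

The scheme of self-simulation with error correction comes from G\'acs \cite{Ga} and from Durand, Romashchenko and Shen \cite{DRS}. Cancelling a systematic error by repeating it in different frames is the idea behind composite pulses and concatenated decoupling \cite{BHC,KL}. Our chains are Fox derivatives, and the calculation in Step~3 of Section~\ref{square} is a local form of the classical description of the first adjoint cohomology of $\SL_2$ by derivations. No results from these sources are needed in the proof.

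\section{Words and systems}\label{words}

The constants are chosen in the following order. First come absolute constants $C_1$ and $h$ and finite sets $T_0\subset T_1\subset T$. Next come integers $m$, $f$ and $k$, then a large power $D$ of $10$, then a precision $K$, and finally a small radius $r$. A quantity is \emph{moderate} if it is bounded by a polynomial in $\log D$ that depends only on the constants chosen before $D$. The letter $C$ denotes moderate quantities that do not depend on $K$. Constants implied by $O(\cdot)$ may depend on anything chosen before $r$.

Let $\zeta=e^{2\pi i/5}$. For $a\in\mathbb Q(\zeta)$, let $|a|_*$ be the largest modulus of a conjugate of $a$. Let $\mathcal A$ be the ring of power series $s=\sum s_ny^n$ with
\[
D^{\lfloor n/100\rfloor}s_n\in\mathbb Z[\zeta]\quad\text{and}\quad\|s\|=\sum|s_n|_*D^{-n/100}<\infty .
\]
The norm is submultiplicative, and $1+s$ is a unit if $s_0=0$ and $\|s\|<1$. Let $R$ be the ring of rational functions in $\mathcal A[1/y]$; it contains $1/10$. The \emph{order} of an element of $R$ is its order of vanishing at $y=0$. An element is \emph{moderate} if it can be computed from $\zeta$ and $y$ by a moderate number of ring operations and divisions by units, with $y^Cp$ in the unit ball of $\mathcal A$ for every intermediate result $p$. Sums and products of moderately many moderate elements are moderate.

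Matrices are considered up to scalars. We write
\[
u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
l(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix},\quad
d(\lambda)=\begin{pmatrix}\lambda&0\\0&1\end{pmatrix},\quad
\iota=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad Y=d(y^{-6}).
\]
A \emph{tag} is a matrix $g\in\SL_2(R)$ such that the entries of $y^{-2h}(g-I)$ lie in the unit ball of $\mathcal A$. With $s=(g_{11}-1)/y^h$, we have
\begin{equation}\label{four}
g=l\big((g_{21}-s)/g_{11}\big)\,u(y^h)\,l(s)\,u\big((g_{12}-y^h)/g_{11}\big).
\end{equation}
The four arguments lie in the unit ball and have order at least $h$.

The set $T$ of \emph{directions} consists of $\infty$ and finitely many numbers $2^j\zeta^i$, and it is totally ordered. Its subset $T_0$ consists of $1$, followed by the numbers $2^j\zeta^i$ with $1\leq j\leq72$ and $0\leq i\leq4$ in lexicographic order, followed by $\infty$ and then $\zeta$. To obtain $T_1$, insert $C_1$ new directions in each interval determined by $T_0$, including the two end intervals. To obtain $T$, insert $4C_1$ new directions in each interval determined by $T_1$.

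A \emph{descending letter} is a product $H\,d(y^{-L})\,F$ with the following three parts.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item The \emph{length} $L$ is $6$ or $7$.
\item The \emph{head} $H$ is $d(\lambda)$, where $\lambda\in\{1,-1,\zeta,D,1/D\}$, or else it is $u(t)\iota$ or $l(1/t)$, where $t\in T\setminus\{\infty\}$. The \emph{direction} of the letter is $H(\infty)$, which is never $0$.
\item The \emph{foot} $F$ is $I$, or $l(c)$ for an integer $1\leq c<D$, or a \emph{key} $u(\zeta^iny)$ for a positive integer $n$.
\end{itemize}
An \emph{ascending letter} is the inverse of a descending letter, and is given the same head, length and direction. We abbreviate $u(t)\iota Y$ to $a_t$.

A \emph{word} is a sequence of letters and tags, and its \emph{value} is their product. We often use the same symbol for both. The \emph{frame} at a position in a word is the value of the part that precedes it. A word is \emph{descending} if it has no ascending letters, and \emph{moderate} if it has moderately many symbols, all with moderate entries.

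\begin{definition}
A word is \emph{live} if it is a concatenation, possibly empty, of tags and live legs. A \emph{leg} is a word $aWb^{-1}$, where $a$ and $b$ are descending letters and $W$ is live. Its \emph{core} is $V=F_aWF_b^{-1}\in\SL_2(R)$, where $F_a$ and $F_b$ are the feet. The leg is \emph{live} if $a$ and $b$ have the same head and the same length $L$, and $V_{12}$ has order at least $L+3$. It is \emph{blocked} if $V_{12}$ has order $1$ or $3$; in that case its \emph{coefficient} is the leading coefficient of $V_{12}$.
\end{definition}

For small $y$, letters are long geodesic segments, and a live word walks around a finite tree. By induction, its value is $I+O(y^3)$. Its \emph{depth} is the greatest number of nested legs in it. We will use the following two observations throughout.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item If one foot of a leg is a key and the other is not the same key, then the leg is blocked.
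\item Suppose that $W$ is live and $W_{12}$ has order $6j+3$. Then the legs $Y^iWY^{-i}$ are live for $i\leq j$, and the next one is blocked.
\end{itemize}

Consider a finite directed graph with a word on each edge. The \emph{words of the graph} are the subwords of the words read along its paths. A \emph{gap} is the stretch of a path between two consecutive letters; it may contain tags and vertices. A gap \emph{touches} the letter before it if that letter is ascending, and the letter after it if that letter is descending.

\begin{definition}\label{sys}
The graph is a \emph{system} if
\begin{enumerate}
\item no more than $C_1$ tags and vertices occur in succession along a path
\item whenever a gap touches two letters, the first has smaller direction than the second
\item a nonempty gap touches only letters with directions in $T_1$, and an empty gap that touches no letter lies between $Y$ and $Y^{-1}$
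\item the word on each edge begins with $Y^{-1}$ and ends with $Y$.
\end{enumerate}
It is a \emph{draft} if (i)--(iii) hold and each gap containing a vertex touches only letters with directions in $T_0$. It is \emph{sound to depth $d$} if each of its legs $aWb^{-1}$, with $W$ of depth at most $d$, is live or blocked.
\end{definition}

In every construction below, each gap is either inherited unchanged or contains a number of items bounded by an absolute constant that does not depend on $T_1$ or $T$. This determines $C_1$.

By (ii), consecutive legs of a live word have increasing directions. Hence a live word has at most $|T|$ outermost legs, and
\begin{equation}\label{noloop}
\text{no nonempty closed path, read from any of its positions, is live.}
\end{equation}

A draft is turned into a system by placing each vertex $v$ at the middle of a new leg $a_tY\,Y^{-1}a_t^{-1}$, which we call a \emph{station}. To choose $t$, let $t^-$ be the largest direction of an ascending letter that can precede a gap containing $v$, and let $j$ be the largest position that $v$ can occupy in a gap. Take the $j$th direction of $T_1$ after $t^-$, counting from the beginning if there is no such letter. These directions increase along each gap, so (ii) is preserved. Stations have value $I$ and do not affect soundness. We describe systems by their drafts.

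We write $\tau(w)$ for the value of a path $w$. A \emph{labelling} $\rho$ assigns an element of $\mathcal M$ to each edge, and hence to each path. It has \emph{error at most $\eta$ at $y$} on an edge $e$ if $\rho(e)=\exp(X_e)\tau(e)(y)$, where $X_e\in\mathfrak{sl}_2(\mathbb C)$ and $|X_e|\leq\eta$.

Let $\Lambda=\mathrm{End}_R(\mathfrak{sl}_2(R))$. The \emph{chain} of $w=e_1\dotsb e_n$ is
\[
[w]=\sum_j\Ad\big(\tau(e_1\dotsb e_{j-1})\big)\,e_j,
\]
an element of the free left $\Lambda$-module on the edges. If $w$ is moderate and the errors are at most $\eta\leq|y|^C$, then, substituting $X_e$ for $e$,
\begin{equation}\label{fox}
\rho(w)\tau(w)^{-1}=\exp\big([w](X)+O(|y|^{-C}\eta^2)\big).
\end{equation}

\section{Fans and combs}

Let $E_+,E_0,E_-$ be the standard basis of $\mathfrak{sl}_2$. Our first lemma shows that every operator, including minus the identity, is a sum of frames with positive coefficients.

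\begin{lemma}\label{fan}
Let $Z\in\Lambda$, and let $n_1,\dots,n_{72}$ be positive integers. There are descending words $W_1,\dots,W_{72}$ such that the words
\[
B_{j,i}=a_{2^j\zeta^i}\cdot W_j\cdot Yu(\zeta^in_jy),\qquad 1\leq j\leq72,\quad0\leq i\leq4,
\]
satisfy $\sum_{j,i}\Ad\big(u(\zeta^ip_j)B_{j,i}\big)=Z$ for all $p_1,\dots,p_{72}\in R$. If $Z$ is moderate, then so are the $W_j$.
\end{lemma}
\begin{proof}
The operator $\Ad\big(u(zp)\,g\,u(zq)\big)$ is a polynomial of degree at most $4$ in $z$. Its sum over the fifth roots of unity is therefore $5\Ad(g)$. So the sum in the lemma is $5\sum_j\Ad(\iota YW_jY)$, and it suffices to express an arbitrary element of $\Lambda$ as $\sum_{j=1}^{72}\Ad(W_j)$.

Let $\pi$ be the projection onto $E_0$. Then $2\pi=\Ad(Y)+\Ad(d(-1)Y)$, and
\[
2\pi\Ad(a_1)\,2\pi=-4\pi,\qquad
2\pi\Ad\big(l(s)Y^nu(y^{2h})\big)\,2\pi=4(1+2sy^{2h-6n})\pi .
\]
Choosing $n$ large and adding, we see that each multiple $p\pi$, where $p\in R$, is a sum of eight operators $\Ad(W)$ with $W$ descending. Finally, the nine operators $\Ad(g)\pi\Ad(g')$, where $g,g'\in\{I,u(y^{2h}),l(y^{2h})\}$, are a basis of $\Lambda$ over $R$.
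\end{proof}

We call the $360$ words $B_{j,i}$ a \emph{fan}. Whenever we use a fan, its integers $n_j$ are the smallest ones not yet used in a key.

Next we describe a graph that remembers two integers while it visits vertices shared with other parts of the system. Let $\mathcal C$ be a finite set of moderate integers with no nonconstant arithmetic progression of six terms. A \emph{cell} consists of an \emph{entry} for each $\mu\in\mathcal C$ and an \emph{exit} for each $\nu\in\mathcal C$. An entry is a word, or an acyclic graph of words, leading to a vertex of an ambient graph. An exit leads away from such a vertex.

Suppose we are given cells numbered $1,\dots,p$ and operators $Z_1,\dots,Z_p$. A passage through their \emph{comb} has the following shape. It descends a \emph{trunk} $Y^q$. For each word $B$ of the first fan in turn it reads $B$, an entry of the first cell, an ambient path, an exit of that cell, and $B^{-1}$. It then reads $Y$ and does the same with the second fan and the second cell, and so on. It finishes with $Y^{-p-q}$. The part that begins with the key letter of $B$ and ends with the inverse of that letter is a \emph{slot}.

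Number the slots $1,\dots,n$. They fall into groups of five. Give the five slots of the $g$th group the weights $\lambda=\zeta^iy^{q_0+12g}$, for $i=0,\dots,4$, and put $\lambda_0=\lambda_{n+1}=0$. Here $q_0\equiv3\pmod6$ is large enough for the matrices below to be tags, and $6q$ exceeds the order of every $y^6\lambda_i$. The comb is made up of the following rows and columns.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item The \emph{row} $R_i(\mu)$, for $1\leq i\leq n+1$, reads $u((\lambda_i-\lambda_{i-1})\mu)$, the fan word of slot $i$, and a private copy of entry $\mu$. In the last row, the final ascent replaces the fan word and the entry.
\item The \emph{column} $C_i(\nu)$, for $0\leq i\leq n$, reads a private copy of exit $\nu$, the inverse of the fan word of slot $i$, and $u(y^6(\lambda_{i+1}-\lambda_i)\nu)$, followed by $Y$ if a fan has been completed. In the first column, the trunk replaces the exit and the fan word.
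\end{itemize}
These tags are expressed in the frame at the bottom of the trunk; $b$ letters lower down, their arguments are multiplied by $y^{6b}$. All the columns $C_{i-1}(\nu)$ end at one vertex, where all the rows $R_i(\mu)$ begin.

\begin{lemma}\label{comb}
Consider a passage through the comb in which every slot is a live leg with value $I$.
\begin{enumerate}
\item If all its rows have the same index $\mu$ and all its columns have the same index $\nu$, then it is live with value $I$. Otherwise a leg of the trunk is blocked, and all smaller legs are live.
\item The fans can be chosen so that, for all constant $(\mu,\nu)$, the operators $\Ad(\text{frame})$ at the beginnings of the $360$ entries of cell $b$ sum to $Z_b$.
\item For constant $(\mu,\nu)$, the frame at the beginning of each row and each entry is $u(p_1\mu+p_2\nu)\,g$, where $p_1$, $p_2$ and $g$ do not depend on $\mu$ or $\nu$.
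\end{enumerate}
\end{lemma}
\begin{proof}
The value at the bottom of the trunk is $u(s)$, where
\[
s=\sum_{i=1}^n\lambda_i(\mu_i-\mu_{i+1})+y^6\sum_{i=1}^n\lambda_i(\nu_{i-1}-\nu_i).
\]
All its terms have orders congruent to $3$ modulo $6$, so the trunk is blocked unless $s=0$. An integer combination of $1,\zeta,\dots,\zeta^4$ vanishes only when its coefficients are equal. So $s=0$ means that the six row indices around each group form an arithmetic progression, and likewise the six column indices. This proves (i). For constant indices, the tags before slot $i$ multiply to $u(\lambda_i(\mu+y^6\nu))$. This gives (iii), and (ii) follows from Lemma~\ref{fan}.
\end{proof}

\section{Squaring the errors}\label{square}

From now on the edges of a system are either \emph{ordinary} or \emph{frozen}. The frozen edges come in nonempty families of parallel edges whose words differ only in their tags. The \emph{size} of a system is the number of its vertices and ordinary edges.

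\begin{theorem}\label{newton}
Let $S$ be a system with moderate words and size at most $D^7$. There is a system $S'$ with moderate words and size at most $C$ times that of $S$. There is also a map $\phi$ that takes each edge $e\colon v\to v'$ of $S$ to a moderate path in $S'$, respects concatenation, and satisfies $\tau(\phi e)=N_v\tau(e)N_{v'}^{-1}$ for moderate matrices $N_v$. They have the following properties.
\begin{enumerate}
\item The frozen edges of $S'$ are those of $S$, with stations added. The rest of $S'$ does not depend on their tags or on their number.
\item Let $\rho$ be a labelling of $S'$ with errors at $y$ at most $\eta$ on ordinary edges and $\eta'$ on frozen edges, where $\eta,\eta'\leq|y|^C$. There are $\hat y$ and $\hat N_v$, within $|y|^{-C}\eta$ of $y$ and $N_v(y)$, such that $e\mapsto\hat N_v^{-1}\rho(\phi e)\hat N_{v'}$ has errors at $\hat y$ at most $|y|^{-C}\eta^2$ on ordinary edges and $|y|^{-C}(\eta+\eta')$ on frozen edges.
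\item The map $\phi$ only inserts live legs with value $I$. If $S$ is sound to depth $d$, then so is $S'$. To this depth, the coefficient of each blocked leg of $S'$ is that of a blocked leg of $S$, or else belongs to a fixed finite set.
\item If $S$ is sound to depth $d$, then each live word of $S'$ of depth at most $d$ with more than $C$ symbols comes from a live word $W$ of $S$ of depth at most $d$. It is obtained by applying $\phi$ to the complete edges of $W$ and replacing the two incomplete edges by words with at most $C$ symbols. Its value is $PWQ$, where $P$ and $Q$ belong to a fixed finite subset of $\SL_2(\mathcal A)$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the inner graph.} Let $(w_0,w_1,w_2,w_3)=(1,-3,3,-1)$. These weights annihilate quadratic polynomials. Fix $b\equiv3\pmod6$ with $b\geq2h+200$, and put $z(\mu,\nu)=\mu y^b+\nu y^{b+6}$ for $\mu,\nu\in\{0,1,2,3\}$.

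For each ordinary edge $e$, introduce vertices $s_e$ and $t_e$. In Step~4 we will join them by a comb, modified so that its passage with indices $(\mu,\nu)$ has value $u(z(\mu,\nu))$. A \emph{call} of $(\mu,\nu)$ is a word
\[
B\,Y^b\,(\text{passage from $s_e$ to $t_e$})\,u(-z(\mu,\nu))\,Y^{-b}B^{-1},
\]
where $B$ belongs to a fan. The \emph{correction} of $e$ reads, for each of the sixteen pairs in turn, $Y$ and then a fan of calls of that pair; it ends with $Y^{-16}$. Choose the fans so that, over the calls of $(\mu,\nu)$, the operators $\Ad(\text{frame at }s_e)$ sum to the scalar $w_\mu w_\nu$.

Insert the correction at the beginning of $e$. Wherever the original word of $e$ changes from descending to ascending, insert $YY^{-1}$ after any tags there. Now subdivide by inserting an empty edge at the middle of each such $YY^{-1}$, between the correction and the original word, at both ends of $e$, and next to each visit to $s_e$ or $t_e$. We call the resulting edges \emph{pieces}.

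Call a vertex \emph{private} if it has one incoming and one outgoing edge at this stage. Each empty piece has a private end. Each other piece has private ends, is adjacent only to empty pieces, and reads $P^{-1}Q$ with $P$ and $Q$ descending. Notice that the pieces do not depend on the combs. We define $\phi(e)$ to be the path in which each call makes its intended passage.

\emph{Step 2: the outer graph.} For each vertex $v$ of the inner graph, add a \emph{source} $\alpha_v$, a \emph{sink} $\omega_v$, and empty edges $\alpha_v\to v\to\omega_v$. We will add further sources and sinks, and \emph{outer edges} from sources to sinks. There is a special source $\alpha_0$ with an empty edge to every sink, and a special sink $\omega_0$ with an empty edge from every source. There will be no parallel outer edges, and no outer edge from any $\alpha_v$ to any $\omega_{v'}$. A \emph{link} is an outer edge, or a path from $\alpha_v$ to $\omega_{v'}$ whose inner part is a single vertex or a single piece.

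A \emph{rectangle} consists of two sources $1,2$, two sinks $3,4$, four links $x_{ij}$, and descending words $F_1,\dots,F_4$, such that each word $F_ix_{ij}F_j^{-1}$ is live with value $I$. Its chain is
\[
\Ad(F_1)\big([x_{13}]-[x_{14}]\big)-\Ad(F_2)\big([x_{23}]-[x_{24}]\big).
\]
We calculate modulo the $\Lambda$-span of the chains of the rectangles introduced below. For a link $x\colon\alpha\to\omega$, put
\[
\langle x\rangle=[x]-[\alpha\omega_0]+\Ad(x)\big([\alpha_0\omega_0]-[\alpha_0\omega]\big).
\]
The chain of a rectangle is unchanged if $[\,\cdot\,]$ is replaced by $\langle\,\cdot\,\rangle$. We use three rules.

(a) If a link $x$ has the empty word, then $\langle x\rangle\equiv0$, by the rectangle that it forms with $\alpha_0$ and $\omega_0$. Applying this to $\alpha_v\to v\to\omega_v$, and putting $U_v=[\alpha_v\omega_0]-[\alpha_vv]$, we find that a piece $p\colon v\to v'$ and its link $\bar p$ satisfy
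\begin{equation}\label{piece}
[p]\equiv U_v-\Ad(p)U_{v'}+\langle\bar p\rangle .
\end{equation}

(b) For each tag $t$ that we need, create a reference edge $x_t$ with word $t^{-1}$ and with its own source and sink. Put $\gamma(t)=-\Ad(t)\langle x_t\rangle$. Any other outer edge $x$ with word $t$ forms a rectangle with $x_t$ and two new empty edges. Hence $\langle x\rangle\equiv\gamma(t)$.

(c) Suppose that links $x$ and $x'$ have a common source, and that their values satisfy $x'=xt$ for a tag $t$. Add a source, with an empty edge to the sink of $x$ and an edge reading $t$ to the sink of $x'$. Provided that this makes a rectangle, we obtain $\langle x'\rangle\equiv\langle x\rangle+\Ad(x)\gamma(t)$. Likewise, if the sink is common and $x'=tx$, then by adding a sink we obtain $\langle x'\rangle\equiv\gamma(t)+\Ad(t)\langle x\rangle$. In particular, applying the rule to new edges reading $t$ and $tt'$,
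\begin{equation}\label{cocycle}
\gamma(tt')\equiv\gamma(t)+\Ad(t)\gamma(t').
\end{equation}

\emph{Step 3: the chains of the pieces.} Since $\Lambda$ is a full matrix ring, the quotient module has the form $\mathfrak{sl}_2(R)\otimes_RV$. Let $\partial g$ be the traceless part of $(dg/dy)g^{-1}$. We claim that there are $\xi\in V$ and $X_0\in\mathfrak{sl}_2\otimes V$ such that every piece $p$ satisfies
\begin{equation}\label{rigid}
\langle\bar p\rangle\equiv\Phi(p),\qquad\text{where}\quad\Phi(g)=\partial g\otimes\xi+(1-\Ad g)X_0 .
\end{equation}
Let $x=y^n$, where $n$ is moderate and so large that all the matrices close to $I$ in the calculation that follows are tags. The arguments $s$ and $q$ below are moderate multiples of high powers of $y$. We write equality for congruence.

First we determine $\gamma$. Let $\delta(a)=\mathrm{diag}(a,1/a)$. The elements $(1+x)^{\pm2}-1$ are units, so after subtracting a coboundary $(1-\Ad g)X$ we can assume that $\gamma(\delta(1+x))\in E_0\otimes V$. Diagonal tags commute, so $\gamma(\delta(a))=E_0\otimes\chi(a)$ for each of them.

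Let $A_+(s)$, $A_0(s)$ and $A_-(s)$ be the components of $\gamma(u(s))$. Conjugating by $\delta(a)$ gives
\[
A_-(a^2s)=a^{-2}A_-(s),\qquad A_0(a^2s)=A_0(s),\qquad A_+(a^2s)=a^2A_+(s)+2a^2s\chi(a).
\]
As $u(s)$ commutes with $u(x)$, we have $xA_-(s)=sA_-(x)$, and the first equation forces $A_-=0$. The same commutation then gives $xA_0(s)=sA_0(x)$, and the second equation forces $A_0=0$. So $A_+$ is additive. Subtracting the third equation for $a=1-q$ from that for $a=1+q$, we obtain
\[
A_+(qs)=qA_+(s)+s\Delta(q),
\]
where $\Delta(q)$ does not depend on $s$. It follows that $\Delta$ is additive and satisfies the Leibniz rule. It extends, by $\Delta(p)=(\Delta(xp)-p\Delta(x))/x$, to all the elements of $R$ that occur in computing the entries of our tags. A derivation vanishes on $\zeta$, so $\Delta(q)=q'\xi$, where $\xi=\Delta(y)$. By the symmetry between $q$ and $s$, we have $A_+(s)=s'\xi+s\kappa_+$ for some $\kappa_+\in V$. Also $\chi(a)=(a'/a)\xi$. In the same way, $\gamma(l(s))=E_-\otimes(s'\xi+s\kappa_-)$.

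Subtract $\partial g\otimes\xi$, and then a coboundary from $E_0\otimes V$, so that $\gamma$ vanishes on every $\delta(a)$ and $u(s)$. The $E_0$-component of the relation
\[
u(x)l(x)=l(x/a)\,\delta(a)\,u(x/a),\qquad a=1+x^2,
\]
now gives $\kappa_-=0$. Factorising as in \eqref{four}, with a high power of $y$ in place of $y^h$, we conclude that the original $\gamma$ agrees with $\Phi$ on all the tags required.

For empty pieces, \eqref{rigid} is rule (a). Let $p=P^{-1}Q$ be a piece from $v$ to $v'$. Let $t$ be $u(x)$ or $l(x)$, and let $\tilde t=p^{-1}tp$. As $n$ is large, the words $PtP^{-1}$ and $Q\tilde tQ^{-1}$ are live. Add a source $\alpha'$, a sink $\omega'$, an edge $\alpha_v\to\omega'$ reading $P^{-1}Q\tilde t$, and edges $\alpha'\to\omega'$ and $\alpha'\to\omega_{v'}$ reading $P^{-1}Q$. Apply rule (c) at each of the four corners of the cycle that these edges form with $\bar p$. The words $F_i$ that are needed are $P$, $Pt$, $Q$ and $Q\tilde t$. We obtain
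\[
\langle\bar p\rangle+\Ad(p)\gamma(\tilde t)=\gamma(t)+\Ad(t)\langle\bar p\rangle .
\]
Since $\Phi(p)$ satisfies the same equation, $\langle\bar p\rangle-\Phi(p)$ is fixed by $\Ad u(x)$ and $\Ad l(x)$. It is therefore zero, which proves \eqref{rigid}.

Each ring operation in the computation of a tag has cost a bounded number of instances of \eqref{cocycle}. So each congruence \eqref{rigid} uses moderately many rectangles, with moderate coefficients. Fix lifts of $\xi$ and $X_0$ to the free module, and absorb $X_0$ into each $U_v$.

\emph{Step 4: the combs.} Sum \eqref{piece} and \eqref{rigid} over the pieces of $\phi(e)$, with their frames. The sum telescopes, except that the terms corresponding to the passages are missing. Those terms add up to
\[
\sum_{\mu,\nu}w_\mu w_\nu\big(U_{s_e}-\Ad u(z(\mu,\nu))U_{t_e}+\partial u(z(\mu,\nu))\otimes\xi\big)=0 .
\]
Hence the contribution of the pieces to $[\phi e]$ is
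\[
U_v-\Ad\tau(e)\,U_{v'}+\partial\tau(e)\otimes\xi-\sum_jZ_j\mathcal R_j,
\]
where the $\mathcal R_j$ are chains of rectangles and $Z_j\in\Lambda$.

Make each of these rectangles into a cell, with $\mathcal C=\{0,1,2,3\}$. Entry $0$ reads $F_1$ and leads to source $1$; the other entries read $F_2$ and lead to source $2$. Exit $0$ leaves sink $3$ and reads $F_3^{-1}$; the other exits leave sink $4$ and read $F_4^{-1}$. Join $s_e$ to $t_e$ by the comb of these cells and the operators $Z_j$. Add a tag $u(\cdot)$ at the end of its last column, and another at the end of its last row, so that the passage $(\mu,\nu)$ has value $u(z(\mu,\nu))$. The intended passages cross each cell by the appropriate link.

The passages contribute $\sum w_\mu w_\nu[\text{passage }(\mu,\nu)]$ to $[\phi e]$. By Lemma~\ref{comb}(iii), the coefficient of a row $R_i(\mu)$ in a passage is a quadratic polynomial in $\nu$, so it cancels in this sum. The frame at which a column begins, relative to the beginning of the entry, is $F_3$ or $F_4$ whichever entry was used. So the columns cancel too, on summing over $\mu$. By Lemma~\ref{comb}(ii), and because $w_0=1$ and $w_1+w_2+w_3=-1$, the links contribute exactly $\sum Z_j\mathcal R_j$. Thus, in the free module,
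\[
[\phi e]=U_v-\Ad\tau(e)\,U_{v'}+\partial\tau(e)\otimes\xi .
\]
Now add stations; these account for the matrices $N_v$. Statement (ii) follows from \eqref{fox}, with $\hat y=y+\xi(X)$ and the changes of coordinates $\exp U_v(X)$. Statement (i) and the bound on the size are clear. So are the conditions for a draft, because the letters that touch a new vertex have directions in $T_0$, and each fan is read in increasing order of direction.

\emph{Step 5: soundness.} We argue by induction on the length of a leg. At the same time we prove that each live leg that begins or ends with the key letter of a slot is a slot crossed by its intended link.

If just one end of a leg has the key of a given slot, then the leg is blocked. Suppose that both ends have it. The interior then consists of an entry, a path from a source to a sink of the same rectangle, and an exit. If the corresponding link is an outer edge, then it is the only such path. Indeed, any other path would have to leave a comb or enter one through an unmatched key letter.

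Otherwise the path crosses the inner graph from $v$ to $v'$. If the link has the empty word, then the inner path is live. It consists of the intended vertex or piece together with a closed path, because an empty piece has a private end. By \eqref{noloop}, the closed path is trivial. If the link contains a piece $P^{-1}Q$, then the inner path begins and ends with this piece. The entry cancels the first $P^{-1}$ and the exit cancels the last $Q$. If the piece occurred twice, then the closed path from the beginning of the first $Q$ to the beginning of the last $Q$ would be live, which contradicts \eqref{noloop}. So the link is the intended one, and the leg is live with value $I$.

It follows that a leg with either of its end letters in a comb, outside the slots, lies within one passage, and Lemma~\ref{comb} applies to it. A call that makes the wrong passage is blocked in $Y^b$. One that returns as a different call is blocked at its key, if not before. Hence a correction is live only if it is traversed as intended.

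Consider any other leg, and delete the slots inside it. What remains is the end of an entry, then an outer edge or a path through the inner graph, then the beginning of an exit; any of these parts may be absent.

In the case of an outer edge, delete the auxiliary tags of Steps~2 and~3. They have such high order that they do not affect liveness. By construction we are left with a subword of $PP^{-1}QQ^{-1}$, for a single piece $P^{-1}Q$. So the leg is live.

In the case of an inner path, an entry that contains letters leads to the private initial vertex of a piece $P^{-1}Q$, and its letters are those of $P$. If the path follows this piece, then these letters form live legs with $P^{-1}$. If it leaves for $\omega_v$ at once, then they form no legs, since the exits from this sink contain no letters. The same remarks apply to exits. So each remaining leg has its two end letters in the inner graph. It either lies within a correction, or becomes a leg of $S$ with the same core when the inserted legs are deleted.

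This proves (iii). The same description of live words proves (iv); the factors $P$ and $Q$ there come from auxiliary tags.
\end{proof}

\section{Turn graphs}\label{turns}

The entries of a tag may be complicated rational functions. We now replace tags by letters.

\begin{lemma}\label{factory}
Let $s$ lie in the unit ball of $\mathcal A$ and have order at least $h$. Let $\bar s$ be its truncation modulo $y^{2K}$, and let $t\in T\setminus\{\infty\}$. There are live legs with direction $t$, without tags, whose values are $u(\bar s)$ and $l(\bar s)$. They have at most $CK^3$ letters and satisfy Definition~\ref{sys}(ii) and (iii). All their cores are lower unipotent, and the lengths of the letters of any nested sequence of legs add up to at most $2K+6$.
\end{lemma}
\begin{proof}
Expand the coefficients of $\bar s$ in base $D$. Then $\bar s$ is a sum of terms $\pm\zeta^iD^jc\,y^n$, where $1\leq c<D$ and $|j|\leq n/100+2$, with at most $n$ terms for each $n$. The leg $(Yl(c))\,Y\,Y^{-1}Y^{-1}$ has value $l(cy^6)$. Enclosing a word with value $l(s')$ by a letter $d(\lambda)d(y^{-L})$ and its inverse multiplies $s'$ by $y^L/\lambda$. Enclosing it by $l(1)Y$ and its inverse multiplies $s'$ by $y^6$.

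List the terms by increasing $n$, and choose a binary tree whose $p$th leaf has depth at most $2\log_2p+2$. For a term of order $n$ this is at most $4\log_2n+2$. Walk around the tree, using the letters $l(1)Y$ and $Y$ for the two branches. At each leaf attach the leg for $c$, enclosed by letters that supply the factor $\pm\zeta^iD^j$ and bring the total order at the root to $n-6$. Both lengths $6$ and $7$ are available, so this is possible for all $n\geq h$ if $h$ is a large absolute constant. Finally, enclose the whole word by $a_t$ or by $l(1/t)Y$. If $\bar s=0$, use a station instead.
\end{proof}

We call these legs \emph{factories}. By \eqref{four}, a tag can be replaced by four factories. We give them directions in $T\setminus T_1$ by the rule that we used for stations.

Suppose that all tags of a system have been replaced in this way. Cut each letter between $d(y^{-L})$ and its foot. At each vertex of the system, merge the last letters $Y$ of the incoming edges, and merge the first letters $Y^{-1}$ of the outgoing edges. The cuts are the vertices of a \emph{turn graph}.

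Each vertex has a \emph{type}, which consists of the sense ($\dn$ or $\up$), head and length of its letter. Writing $A=Hd(y^{-L})$, the edges have the values
\begin{equation}\label{forms}
FA\ \ (\dn\dn),\qquad A^{-1}F^{-1}\ \ (\up\up),\qquad A^{-1}A'\ \ (\up\dn),\qquad I\ \ (\dn\up).
\end{equation}
In the third form the directions increase. In the fourth, both letters are $Y$. An end of an edge is \emph{lower} if it contributes a factor $A^{\pm1}$ or $A'$ to \eqref{forms}, and \emph{upper} otherwise. We will also allow \emph{decorated} edges, whose values are those of \eqref{forms} multiplied on each side by a matrix $u(s)$, where $s$ is a polynomial of order at least $h$.

An \emph{excursion} is a path from a $\dn$ vertex to an $\up$ vertex that reads a foot, a live word, and an inverse foot. Its depth is that of the live word, and its value is $l(c)+O(y)$ for an integer $c$ with $|c|<D$. It is \emph{sound} if the upper right entry of its value has order $1$ or $3$, or if this order is at least $L+3$ and the two ends have the same head and the same length $L$.

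\section{A system that copies turn graphs}\label{copy}

We construct a system $M$ of size $O(D^6)$ that can reproduce a turn graph with nearly $D^8$ edges, with $y^k$ in place of $y$. The description of the turn graph is held in the frozen edges of $M$, and $M$ reproduces these as well.

The \emph{kind} $\K$ of an undecorated edge consists of the types of its ends and its foot, except that the integer $n$ in a key $u(\zeta^iny)$ is omitted. The number of kinds is at most a constant multiple of $D$.

Let $\mathcal C$ consist of the first $D^4$ positive integers whose ternary digits are $0$ or $1$. They are less than $D^8$ and contain no nonconstant three-term progression. A \emph{record} is a vector $\n=(n_0,\dots,n_4)$ of integers in $[0,D^8)$, and we put $\hat\n=\sum n_jy^{6j}$. The record of an edge consists of a \emph{code} $(\mu,\nu)\in\mathcal C^2$, the numbers of its two ends, and the integer in its key, or $0$ if it has none. For each kind, suppose that a list of records with distinct codes is given.

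The \emph{side} of an end of an edge consists of its sense, together with its direction if it is lower, or the word `upper' otherwise. To each side we allot $2m+7$ \emph{orders}: five consecutive ones for a record, one for a name, one for a mode, and $2m$ for codes. All are distinct, congruent to $3$ modulo $6$, and in $[f,3f/2]$. This is possible with $f$ linear in $m$ and $f\geq10h+24m+10^4$. Choose $k$ and $J$ with
\begin{equation}\label{consts}
k\equiv3\pmod6,\qquad4f\leq k\leq4f+6,\qquad3f/2+3\leq6J\leq2f-3 .
\end{equation}
We fix $m$ so large that $2^m\geq11k$.

\emph{Devices.} For a kind $\K$, let $g_\K$ be the two-letter word
\[
(YF)(HY),\qquad(HY)^{-1}(YF)^{-1},\qquad(HY)^{-1}(H'Y),\qquad\text{or}\qquad YY^{-1},
\]
according to its form in \eqref{forms}, where a key $F$ is replaced by $I$. The position between the two letters is the \emph{turn}. A tag $u(s)$ that lies $j$ letters of length $6$ above the turn can be moved there as $u(y^{6j}s)$. One that lies $j$ such letters below it, under a head $H$, becomes $Hu(y^{-6j}s)H^{-1}$. We always state the arguments of tags \emph{as read at the turn} in this way.

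The \emph{device} of a record $\n$ is a frozen edge, from a vertex $s$ to a vertex $t_0$ that both belong to $\K$, with the word
\[
u(y^{o}\hat\n)\ g_\K\ u(y^{o'}\hat\n).
\]
Here $o$ and $o'$ are the first record orders of the two sides. There is one device for each listed record, and a \emph{null} device with $\n=0$.

When we form a turn graph, we do not replace the tags of devices by factories. Instead we merge the parallel frozen edges everywhere except at their turns. The devices of a kind then give parallel decorated edges, and the null device gives an undecorated edge. We reserve in advance two numbers for the ends of these edges.

\emph{Choosers.} Let $p$ be an affine function of a record. A \emph{chooser} for $u(p)$ is a chain of $40$ bundles of $D$ parallel edges, one bundle for each base-$D$ digit of a record. Its edges carry tags such that the path selecting $\n$ has value $u(p(\n))$. We use the same construction for conjugates of the group of matrices $u(s)$.

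\emph{Correctors.} We extend each family of devices by parts leading from $t_{i-1}$ to $t_i$, for $i=1,\dots,m$. Let $o_i$ and $o_i'$ be the code orders of the target side. The $i$th part is a comb with one cell and index set $\mathcal C$, with its first column and last row extended so that its passage $(\mu,\nu)$ reads
\[
u(\nu y^{o_i})\ a_t\,(\text{comb})\,a_t^{-1}\ u(\mu y^{o_i'})\ Y^{\pm1}.
\]
If the target has sense $\dn$, then $t=1$ and the last letter is $Y$. Otherwise $t=\zeta$ and the last letter is $Y^{-1}$.

To define the cell, let $G_i$ be $g_\K$ followed by $i-1$ of these letters $Y^{\pm1}$. Let $P$ and $Q$ be the shortest descending words for which $PG_iQ^{-1}$ is a live leg with value $I$ that encloses the turn. Write $u_P(s)=Pu(s)P^{-1}$ and $u_Q(s)=Qu(s)Q^{-1}$. Put
\[
c_i(\n)=y^{o'}\hat\n+\sum_{j<i}(n_1y^{o_j}+n_0y^{o_j'}).
\]
Entry $\mu$ leads to $s$, and exit $\nu$ leaves $t_{i-1}$. They read, respectively,
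\begin{equation}\label{cell}
Y^{j}\ u_Q\big({-c_i(\n')}-n_1'y^{o_i}\big)\ u_P(-y^o\hat\n'')\ P
\qquad\text{and}\qquad
Q^{-1}\ u_Q(\nu y^{o_i})\ Y^{-j}.
\end{equation}
Here $\n'$ and $\n''$ are selected by two choosers, except that $n_0''$ is fixed to be $\mu$. The exponent $j$ is such that exactly $J$ letters separate the key from the turn. The operator $Z$ of the comb is defined by
\begin{equation}\label{minus}
\Ad(a_t)\,Z\,\Ad(Y^jQ)=-1 .
\end{equation}

\emph{Programs.} For each head $H$ and length $L$, fix a \emph{stem}: a descending word with value $Hd(y^{-kL})$. It reads $HY$ and $Y^m$, then three letters $d(y^{-7})$ if $L=7$, and then letters $Y$. For each type there is a vertex of $M$ called its \emph{hub}, which we picture $m+2$ letters above the bottom of the stem. If a vertex of a turn graph has number $v$ and length $L$, and $o_v$ is the name order for its sense and direction, then we put
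\[
N_v=Y^{m+2}\,u(-v\,y^{o_v+kL}).
\]
Read at the top of the stem, the name in this matrix has order $o_v$.

Each kind has programs in two \emph{modes}. In mode $0$, a record stands for the undecorated edge that it describes. In mode $1$, it stands for the decorated edge given by its own device. In either mode, let $e\colon v\to v'$ be this edge, and write $G=G_{m+1}$. Then
\begin{equation}\label{macro}
N_v\,\tau(e)(y^k)\,N_{v'}^{-1}=W\,u(p(\n))\,G\,u(p'(\n))\,W',
\end{equation}
where $W$ follows the stem from the hub of $v$ to the position of $s$, and $W'$ follows the stem from the position of $t_m$ to the hub of $v'$. The functions $p$ and $p'$ are affine. Read at the turn, each is $O(y^k)$, apart from the name at a lower end.

The two unipotent groups at the ends of $G$, read at the turn, fix points other than $0$. Choose a nonscalar matrix $X$ over $\mathbb Z[\zeta]$, with entries at most a constant multiple of $D$, whose two fixed points include these points and exclude $0$. Then $X_{12}\neq0$. With $o_*$ the mode order of the source side, put
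\[
\theta=(I+y^{o_*}X)^2/\det(I+y^{o_*}X).
\]
Let $\theta_1$ and $\theta_2$ be this matrix moved to the two ends of $G$. They are upper triangular, and $\theta_1G=G\theta_2$.

For each mode $\beta$ we add a \emph{first half}, from the hub of $v$ to $s$, and a \emph{second half}, from $t_m$ to the hub of $v'$. They read
\[
W\ \theta_1^\beta\ \big\{\theta_1^{-\beta}u(p(\n'))\theta_1^\beta\,u(-y^o\hat\n')\big\}
\qquad\text{and}\qquad
\big\{u(-c_{m+1}(\n''))\,\theta_2^{-\beta}u(p'(\n''))\theta_2^\beta\big\}\ \theta_2^{-\beta}\ W',
\]
where each pair of braces is a single chooser.

This completes the draft of $M$. All the matrices used as tags are indeed tags, by the lower bound on $f$. There are $O(D)$ kinds. Each has $O(D^4)$ rows and columns, and each of these has $O(D)$ edges, with constants independent of $D$. So $M$ has moderate words and size at most $CD^6$. \emph{Its ordinary part does not depend on the lists.}

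Consider a path from hub to hub that uses modes $\beta$ and $\beta'$ in its two halves, the device $\n$, and live passages through the correctors. Its value is
\begin{equation}\label{disc}
W\,u(p(\n'))\ \theta_1^\beta\,u(\epsilon)\,G\,u(\epsilon')\,\theta_2^{-\beta'}\ u(p'(\n''))\,W' .
\end{equation}
The coefficients of $\epsilon$ and $\epsilon'$ are the entries of $\n-\n'$ and $\n-\n''$, and the differences between the codes of the passages and the code of $\n''$. We call these numbers, and $\beta-\beta'$, the \emph{discrepancies} of the path. If they all vanish, then the value is \eqref{macro}, and we denote the path by $\phi(e)$.

We say that $M$ \emph{describes} a turn graph $\Gamma$ if the listed records are exactly those of the undecorated edges of $\Gamma$, and the decorated edges of $\Gamma$ are exactly those given by the listed devices.

\begin{theorem}\label{copier}
Suppose that $M$ describes $\Gamma$, and that all excursions of $\Gamma$ of depth less than $d$ are sound.
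\begin{enumerate}
\item The system $M$ is sound to depth $d$. To this depth, the coefficient of each blocked leg belongs to a fixed finite set, or else it is the leading coefficient of $\tau(w)_{12}$ for one of these excursions $w$ for which that entry has order $1$ or $3$.
\item Each live word of $M$ of depth at most $d$ consists of at most $C$ symbols and at most $|T|$ paths $\phi(w)$, where each $w$ is an excursion of depth less than $d$.
\item Suppose that the leading coefficients in (i) lie in a given finite set, that $|\tau(w)(y)|\leq A$ for these excursions and $|y|\leq r$, and that $Ar^{k/2-10}\leq1$. Then the value of each word in (ii) differs by $O(1)$ on $|y|\leq r$ from a member of a fixed finite set of functions holomorphic at $0$. The implied constant does not depend on $A$, $r$ or $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on the length of a leg. We show at the same time that a live slot has value $I$. Lemma~\ref{comb} then deals with the legs of a comb outside its slots, and it shows that a corrector inside a live word contributes only its two code tags and its letter $Y^{\pm1}$.

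Disregarding stations and these passages, any other leg descends until it reaches a turn, or else it turns back within a cell. The latter happens when the last letter of $P$ meets a device, or when a device and at most $m$ further letters meet $Q^{-1}$. Such legs are live, because their tags have order at least $f$ at the turn.

So consider a leg that reaches a turn. At the turn there is a sequence of live legs, the \emph{children}, with increasing directions and with devices between them. By induction, using Case~3 below, each child either turns back within a cell or consists of a whole stem enclosing $\phi(w)$. In the latter case $w$ is an excursion that falls under the second alternative in the definition of soundness. The value of that child is then $I+O(y^k)$, multiplied by the tags of the adjacent programs and devices. On each side of the child, the names supplied from above and from below leave their difference at the name order. We count this difference as one more discrepancy.

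\emph{Case 1: the leg begins at most $J$ letters above the turn.} Above the turn its letters are $Y^{\pm1}$, except for possible feet $l(c)$ at the turn itself. Every tag that matters has order at least $f$ there. So the core $V$ at the turn satisfies
\begin{equation}\label{test}
V_{12}=\sum_o\kappa_oy^o+O(y^{2f}),
\end{equation}
where $o$ runs through the allotted orders and the $\kappa_o$ lie in a fixed finite set. By \eqref{consts}, these legs are live or blocked. Furthermore, all $J$ of them are live if and only if every $\kappa_o$ vanishes.

Suppose that the path comes from a program and leaves by a program, or that it uses an entry and an exit of the same cell. Each side occurs at most once at the turn, because the directions increase. None of the unipotent groups involved fixes $0$, and neither does $X$. Hence each $\kappa_o$ is a nonzero multiple of the one discrepancy allotted to $o$, if there is one. In the case of a cell, the discrepancies are the coefficients left over when \eqref{cell} is combined with the device and its correctors. So all $J$ legs are live if and only if all the discrepancies vanish.

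\emph{Case 2: an end of the leg has a key.} The leg is blocked unless both ends belong to the same slot. In that event the first and last devices at the turn belong to the same family, so there is only one device, $\n$ say. By Case~1 and \eqref{cell}, we have $\n'=\n''=\n$, the earlier correctors are passed with the code of $\n$, and $(\mu,\nu)$ is that code. Therefore the slot is live with value $I$, and the path through it is determined by $(\mu,\nu)$. The null device is excluded, as $0\notin\mathcal C$. For the same reason the null device always leaves a discrepancy in a program.

\emph{Case 3: the leg begins more than $J$ letters above the turn and has no key.} Then the path comes from a program and leaves by a program. By Case~1 all the discrepancies vanish. So each device at the turn belongs to a path $\phi(e)$, and the ends of these edges $e$ agree with the ends of the excursions in the children. The part between the two hubs is therefore $\phi(w)$ for an excursion $w$, whose depth is less than $d$.

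At $j$ letters above the turn, the value is $Y^j\tau(w)(y^k)Y^{-j}$, modified in the obvious way past any letters of length $7$. It is multiplied by tags that have order at least $f$ when read at the top of the stem. Suppose that $\tau(w)_{12}$ has order $1$ or $3$. As $k\equiv3k\equiv3\pmod6$, the legs are live until one is blocked, with the same leading coefficient. This happens below any letter other than $Y$. Otherwise the two stems are identical, and $\tau(w)_{12}(y^k)$ has order at least $k(L+3)$. Then every leg up to the top of the stem is live, and the excursion contributes $I+O(y^k)$ there. This completes the induction, and proves (i) and (ii).

For (iii), replace each $\tau(w)$ by its value $l(c)$ at $y=0$, multiplied by $u(\kappa y^n)$ if its upper right entry has leading term $\kappa y^n$ with $n\in\{1,3\}$. This leaves finitely many possible values for the live word. By Cauchy's estimates and Case~3, the replacement changes the value at each height of the stem that is reached by a live word by $O(Ar^{-10}|y|^k)$. In Case~1 there is a further factor of at most $|y|^{-6J}\leq|y|^{-k/2}$. So the total change is $O(Ar^{-10}|y|^{k/2})$, which is $O(1)$ and vanishes at $0$. The assertion follows.
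\end{proof}

\begin{lemma}\label{correct}
There is a moderate $C'$ with the following property. If a labelling of $M$ has errors at $y$ at most $|y|^{2^mK+C'}$ on ordinary edges and $|y|^{K+C'}$ on frozen edges, then it has error at most $|y|^{2^mK}$ on each path $\phi(e)$.
\end{lemma}
\begin{proof}
Fix a record with code $(\mu,\nu)$. Write the label of the intended path from $s$ to $t_{i-1}$ as $\tau_i\exp X_i$, where $\tau_i$ is its value. For the moment, ignore all other errors. The same path occurs in each slot of the $i$th corrector. By \eqref{cell}, it ends there in the frame $Y^jQ\,u(-\nu y^{o_i})$, relative to the beginning of the entry. By \eqref{minus}, the leg $a_t(\text{comb})a_t^{-1}$ has label $\exp(-\Ad u(-\nu y^{o_i})X_i)$, to first order. As this leg is preceded by $u(\nu y^{o_i})$, it cancels $\exp X_i$. Hence
\[
|X_{i+1}|\leq|y|^{-C}(|X_i|^2+\eta),
\]
where $\eta$ bounds the errors on ordinary edges. Apply this $m$ times.
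\end{proof}

\section{Renormalisation}\label{renorm}

Let $S_0=M$, and apply Theorem~\ref{newton} $m$ times to obtain systems $S_1,\dots,S_m$. Let $K$ be a moderate integer that is a sufficiently large multiple of all the constants $C$ and $C'$ associated with these systems. Let $\Gamma$ be the turn graph of $S_m$, with factories of precision $K$.

The vertices and undecorated edges of $\Gamma$ do not depend on the lists of records. Their number, and the integers in the keys, are at most $CK^3D^6$. This is less than $D^8$ when $D$ is large, and we now fix $D$. Number the vertices of $\Gamma$, respecting the reserved numbers. Give the undecorated edges distinct codes, and take their records as the lists. \emph{Then $M$ describes $\Gamma$.}

Each edge of $S_m$ is a path in $\Gamma$. Composing all the substitutions, we obtain for each edge $e$ of $\Gamma$ a path $\Psi(e)$ in $\Gamma$. Its value in $S_m$ is $\mathcal N_v\tau(e)(y^k)\mathcal N_{v'}^{-1}$, for moderate matrices $\mathcal N_v$.

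Call a labelling of $\Gamma$ \emph{admissible at $y$} if $0<|y|\leq r$ and all its errors at $y$ are at most $|y|^{10K}$.

\begin{lemma}\label{trap}
Let $r$ be small, and let $\rho$ be admissible at $y$. There are $y'$ and $\mathcal N_v'$, within $|y|^K$ of $y^k$ and $\mathcal N_v(y)$, such that $\rho'(e)=(\mathcal N_v')^{-1}\rho(\Psi e)\,\mathcal N_{v'}'$ is admissible at $y'$.
\end{lemma}
\begin{proof}
By Lemma~\ref{factory}, a factory amplifies errors by $O(|y|^{-2K-6})$, and truncation costs $O(|y|^{2K})$. So $\rho$ induces a labelling of $S_m$ with errors at most $|y|^{3K/2}$. Apply Theorem~\ref{newton}(ii) $m$ times. We obtain a labelling of $M$ that satisfies the hypotheses of Lemma~\ref{correct} at a point $\hat y$ within $|y|^{K+C}$ of $y$. That lemma and \eqref{macro} show that $\rho'$ has errors at most $|\hat y|^{2^mK-C}$ at $y'=\hat y^k$. As $2^m\geq11k$, this is at most $|y'|^{10K}$.
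\end{proof}

We can now control all excursions at once. For an excursion $w$, let $\sigma(w)$ be its value when each complete set of four factories is replaced by the tag that it approximates. If $w$ lies inside a factory, then $\sigma(w)=\tau(w)$.

\begin{theorem}\label{control}
There are a constant $A$, a finite set $\mathcal B\subset\mathbb C\setminus\{0\}$, and $r>0$ such that, for every excursion $w$ of $\Gamma$,
\begin{enumerate}
\item $w$ is sound, and if $\tau(w)_{12}$ has order $1$ or $3$, then its leading coefficient lies in $\mathcal B$
\item $|\sigma(w)(y)|\leq A-1$ and $|\tau(w)(y)|\leq A$ for $|y|\leq r$
\item $|\rho(w)-\sigma(w)(y)|\leq|y|^{K/2}$ whenever $\rho$ is admissible at $y$.
\end{enumerate}
\end{theorem}

In (iii) we use the appropriate lift of $\rho(w)$ to $\SL_2(\mathbb C)$.

\begin{proof}
Let $\mathcal B$ be the union of the fixed finite sets of coefficients in Theorems~\ref{newton}(iii) and~\ref{copier}(i). There are finitely many excursions inside factories, and for them the assertions follow from Lemma~\ref{factory}. For the others we use induction on the depth $d$.

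Observe that $\tau(y)$ is itself admissible at $y$. So (iii) implies that $\tau(w)$ and $\sigma(w)$ agree to order $K/2$. By induction, then, the legs inside $w$ remain live when factories are replaced by tags. Hence $w$ corresponds to the interior of a leg of $S_m$, of depth at most $d$. If an end of $w$ is next to the turn of a device, we can complete this leg with the null device. The matrix $\sigma(w)$ is the core of this leg, up to decorations of order at least $h$ at its ends. These decorations do not affect the conclusions.

By Theorem~\ref{copier}(i) and Theorem~\ref{newton}(iii), this leg is live, or else it is blocked with coefficient in $\mathcal B$. So (i) will follow from (iii).

By Theorem~\ref{copier}(iii) and Theorem~\ref{newton}(iv), $|\sigma(w)|$ is bounded on $|y|\leq r$ by a constant that does not depend on $A$, $r$ or $d$, provided that $Ar^{k/2-10}\leq1$. Choose $A$ to exceed this constant by $1$, and then choose $r$. So (ii) will also follow from (iii).

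It remains to prove (iii). By Theorem~\ref{copier}(ii) and Theorem~\ref{newton}(iv), $w$ consists of at most $C$ symbols of $S_m$ and at most $|T|$ paths $\Psi(w_j)$, where each $w_j$ is an excursion of smaller depth. The former parts have errors at most $|y|^K$. In $\sigma(w)$ and $\rho(w)$, respectively, the path $\Psi(w_j)$ contributes
\[
\mathcal N_v\,\tau(w_j)(y^k)\,\mathcal N_{v'}^{-1}\qquad\text{and}\qquad\mathcal N_v'\,\rho'(w_j)\,(\mathcal N_{v'}')^{-1},
\]
where $\rho'$ is given by Lemma~\ref{trap}. By induction, $\rho'(w_j)$ is within $|y'|^{K/2}$ of $\sigma(w_j)(y')$, and $\tau(w_j)(y^k)$ is within $|y|^{kK/2}$ of $\sigma(w_j)(y^k)$. By (ii) and Cauchy's estimate, $\sigma(w_j)(y')-\sigma(w_j)(y^k)=O(|y|^{K-1})$. Multiplying out, we obtain
\[
\rho(w)-\sigma(w)(y)=O(|y|^{K-C}),
\]
with constants that do not depend on $d$. As $K$ is much larger than $C$, this is at most $|y|^{K/2}$ when $r$ is small.
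\end{proof}

\section{Proof of Theorem~\ref{main}}

It remains to pass from paths in $\Gamma$ to arbitrary words. In this section $r$ is fixed, and implied constants may depend on it.

For each vertex $v$ of $\Gamma$, choose complex numbers $p_v$ and $q_v$. We require the $q_v$ to be distinct, and the finite sets $\{l(c)(p_v):c\in\mathbb Z,\ |c|<2D\}$ to be disjoint from one another and from $T\cup\{0\}$. Put
\[
B_v=u(p_v)\,\iota\,Y\,u(-q_v).
\]
Fix a very small $y\neq0$. To each labelling $\rho$ we associate the tuple of maps
\[
f_e=B_v^{-1}\rho(e)B_{v'},\qquad e\colon v\to v'.
\]
Let $\mathcal U$ be the set of tuples that come from labellings with errors less than $|y|^{10K}$ at $y$. This is a nonempty open subset of $\mathcal M^N$, where $N$ is the number of edges. To increase $N$, add isolated edges, each with two new ends and value $I$.

\begin{proof}[Proof of Theorem~\ref{main}]
Consider a word in the generators, and repeat it periodically in both directions. Where consecutive edges fit together, the factors $B_v$ and $B_v^{-1}$ cancel. Elsewhere there is a \emph{break}, at which $B_vB_{v'}^{-1}$ remains, with $v\neq v'$. Between breaks we have paths in $\Gamma$.

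By Theorem~\ref{control}(i), every leg in these paths is live or blocked. So each path is a sequence of \emph{survivors} separated by live words, where a survivor is a blocked leg or a letter that lies in no leg. At the ends of a path there may be a foot, or a letter without its foot. We also count the factors $B_v^{\pm1}$ at the breaks as survivors. The legs in a periodic word have bounded length, and a live word has at most $|T|$ outermost legs. Hence this decomposition is periodic, and it has at least one survivor in each period.

By Theorem~\ref{control}(ii) and (iii), each live word contributes $I+O(|y|)$. Each survivor contributes a scalar multiple of $\mathsf R+O(|y|)$, where $\mathsf R$ belongs to a fixed finite set of matrices of rank one. For blocked legs this uses the finiteness of $\mathcal B$. The estimates are uniform over all words and all tuples in $\mathcal U$. The images and kernels, as points of the sphere, are as follows.
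\[
\begin{array}{l|cc}
\text{survivor}&\text{image}&\text{kernel}\\\hline
\text{descending letter with direction }t&t&0\\
\text{ascending letter with direction }t&0&t\\
\text{blocked leg with directions }t,t'&t&t'\\
B_v&p_v&q_v\\
B_v^{-1}&q_v&p_v
\end{array}
\]

The kernel of each survivor differs from the image of the next. Indeed, directions are nonzero. A descending survivor cannot be followed by an ascending one, since together they would form a leg. When the kernel and the next image are both directions, the second is larger, by Definition~\ref{sys}(ii). At a break we have $q_v\neq q_{v'}$. Next to a break, a foot can move a point by some $l(c)$, and the points $p_v$ were chosen to allow for this. Here we also use the fact that a path between breaks with no survivors has distinct ends.

It follows that, for small $y$, each survivor together with the live word after it maps a fixed small disc about the image of the next survivor into a much smaller disc about its own image. It contracts by a factor $O(|y|)$. So a conjugate of our product has an attracting fixed point with multiplier $O(|y|)$. If $y$ is small enough, then its trace has modulus greater than $3$. This proves (i).

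If $w$ is an excursion, then all the discrepancies in $\phi(w)$ vanish. So the proof of Theorem~\ref{copier} shows that $\phi(w)$ contains a live word of greater depth than $w$. By Theorem~\ref{newton}(iii) and Theorem~\ref{control}, $\Psi(w)$ contains an excursion of greater depth than $w$. Starting from a $\dn\up$ edge, we obtain arbitrarily long excursions $w_n$. By Theorem~\ref{control}, the corresponding products $B_v^{-1}\rho(w_n)B_{v'}$ are uniformly bounded on $\mathcal U$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By (i), the open set $\mathcal U$ does not meet $\mathcal E$, and $I\notin\overline S$ for each of its tuples. By (ii), it does not meet $\mathcal H$.

If $P$ is a proper prefix of $P'$, then $P^{-1}P'\in S$. So only a bounded number of prefixes of any one word can have values in a given compact set. We can therefore write $w_n=P_nQ_n$ with $P_n\to\infty$. For $o\in\mathbb H^3$, the points $Q_n(o)$ and $P_n^{-1}(o)$ are a bounded distance apart and leave every compact set. They have a common accumulation point, which lies in both limit sets.
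\end{proof}

\section{Concluding remarks}

The construction cannot be carried out in $\mathrm{PSL}(2,\mathbb R)$, and Lemma~\ref{fan} shows why. The adjoint action of that group preserves a convex cone, so no sum of frames is minus the identity. This positivity is what drives Avila's theorem. Sullivan's theorem does not apply either, because we control only positive words.

The number $N$ that our proof gives is enormous, and we do not know the answer to Problem~\ref{prob} for two generators. Nor do we claim that the semigroups in $\mathcal U$ are free. Since they contain bounded products of arbitrarily many generators, none of them is both free and discrete. It would be interesting to know whether a tuple is uniformly hyperbolic when all nearby tuples generate free, discrete semigroups.

\end{document}
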